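\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Art}{Art}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
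\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\oo}{\mathbf o}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fib}{\mathrm{Fib}}
\newcommand{\ph}{\varphi}

\title[Modular data and reciprocity for Fibonacci composites]{Modular Data and Artin Reciprocity for\\ Type $A$ Composites of the Fibonacci Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Drinfeld centers of the type $A$ composites of the Fibonacci category constructed by He and Liu. Put $K=\Q(\sqrt5)$ and $\ph=(1+\sqrt5)/2$. We show that the simple objects are partition-valued functions on the orbits of $\ph^2$ on $K/\Z[\ph]$, and that the modular data are assembled from Weil representations of the groups of periodic points. Each quadratic form involved is determined up to isometry. We then prove a reciprocity law: the absolute Galois group of $K$ acts on the simple objects through the Artin map. Consequently these centers generate the maximal abelian extension of $K$. The group law on the labels is reconstructed from the integrality of fusion coefficients, and the local Galois action is read from finite flat group schemes contained in the tube algebra.
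\end{abstract}

\maketitle

\section{Introduction}

A composite of two subfactors is described, at the level of bimodules, by a quotient of a free product of tensor categories \cite{BH,IMP}. Two distinct Fibonacci objects have only one finite composite besides the Deligne product, the rank-six category of the $2D2$ subfactor. Liu proved this in the unitary setting \cite{Liu}, and He and Liu removed the unitarity hypothesis \cite{HL1}. They also showed that finite composites of several Fibonacci categories have Hecke fusion rules, and that each ADE diagram gives exactly one composite \cite{HL1,HL2}. For connected diagrams with an edge, the Drinfeld centers are simple modular categories \cite{HL3}.

He and Liu ask for uniform formulas for the ranks and modular data of these centers \cite[Section~6]{HL3}. Beyond $A_1$, the answer was known for $A_2$, by work of Grossman--Izumi \cite{GI}. Schopieray has proposed candidate modular data, obtained by reading Deligne--Lusztig theory at a real quadratic unit, and connects them conjecturally with these categories \cite[Section~3 and Conjecture~8.5]{Sch}. We treat the whole series $A$ and find that it is governed by the class field theory of $\Q(\sqrt5)$.

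Put $K=\Q(\sqrt5)$, $O=\Z[\ph]$, $q=\ph^2$, and
\[
 \{n\}=\ph^n-\ph^{-n},\qquad E_n=(q^n-1)^{-1}O/O,\qquad t_n=|E_n|=\{n\}^2 .
\]
Let $\cC_n$ be the composite of type $A_{n-1}$ and $\cZ_n$ its center. Induction from parabolic subcategories makes $R=\bigoplus_nK_0(\cZ_n)$ a graded ring. A simple object $f$ of $\cZ_d$ is \emph{cuspidal of degree} $d_f=d$ if it occurs in no properly induced object. Each cuspidal $f$ gives a copy of the ring of symmetric functions in $R$, with Schur functions $s_\lambda[f]$ and power sums $p_k[f]$.

\begin{theorem}[Modular data]\label{thm:modular}
The cuspidal objects of degree $d$ correspond bijectively to the orbits of size $d$ of multiplication by $q$ on $K/O$. The simple objects of $\cZ_n$ are the products $\prod_fs_{\lambda(f)}[f]$ with $\sum_fd_f|\lambda(f)|=n$. For $x\in E_n$ in the orbit $f$, put $p_n(x)=p_{n/d_f}[f]$. There are nondegenerate quadratic forms $\theta_n:E_n\to\CC^\times$, with bicharacters $b_n$, such that the modular matrices are the ring automorphisms of $R\otimes\CC$ given by
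\begin{equation}\label{eq:ST}
 \sT p_n(x)=\theta_n(x)\,p_n(x),\qquad
 \sS p_n(x)=\frac{(-1)^{n-1}}{\{n\}}\sum_{y\in E_n}b_n(x,y)^{-1}p_n(y).
\end{equation}
Moreover, for suitable roots of unity $\zeta_n$,
\begin{equation}\label{eq:theta}
 \theta_n\Bigl(\frac u{q^n-1}\Bigr)=\zeta_n^{\Nm u},\qquad
 \theta_{kn}|_{E_n}=\theta_n^k,\qquad
 \sum_{x\in E_n}\theta_n(x)=(-1)^{n-1}\{n\}.
\end{equation}
\end{theorem}

Thus the modular data are of Lie type $GL_n$ in the sense of \cite{Sch}. The conditions \eqref{eq:theta} determine each $\theta_n$ up to isometry. Hence they determine the rank, the dimensions and twists, and the representation of $SL_2(\Z)$ for every $n$. One ambiguity remains when $n\ge6$: we do not prove that the isometries for different $\theta_d$ can be chosen simultaneously (Section~\ref{sec:examples}).

The category $\cC_n$ has a form over $O$, so $G_K=\operatorname{Gal}(\overline K/K)$ permutes the simple objects of $\cZ_n$. This is the action by conjugation of half-braidings. It is not the familiar Galois symmetry of modular data, which factors through a cyclotomic field. Our second result computes it.

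\begin{theorem}[Reciprocity]\label{thm:reciprocity}
The group $G_K$ acts on the simple objects of all $\cZ_n$ through its abelianization, by $\sigma(\prod s_{\lambda(f)}[f])=\prod s_{\lambda(f)}[\sigma f]$. The bijection in Theorem~\ref{thm:modular} can be chosen so that, for every totally positive prime element $\varpi\nmid q^n-1$, the Frobenius element of $(\varpi)$ acts on the orbits in $E_n$ as multiplication by $\varpi$. The field cut out by these orbits is the narrow ray class field of $K$ modulo $(q^n-1)$.
\end{theorem}

Let $c=s_1\cdots s_{n-1}$, and let $\cG_n=\bigoplus_w\Hom(X_wX_c,X_cX_w)$ be the corner of the tube algebra of $\cC_n$ at $X_c$. Its structure constants lie in $O$ and are computed from the Fibonacci associator by rewriting words.

\begin{corollary}[Abelian extensions]\label{cor:fields}
The algebra $\cG_n$ is commutative, and its rank over $O$ is the $2n$-th Fibonacci number. As $n$ varies, the values of its characters generate the maximal abelian extension of $\Q(\sqrt5)$.
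\end{corollary}

So the algebras $\cG_n$ play for $\Q(\sqrt5)$ the role of the division polynomials of an elliptic curve with complex multiplication. Manin asked for such a theory of real multiplication \cite{Man}. Abelian extensions of real quadratic fields have been approached by $p$-adic methods \cite{DK}, and recently in \cite{RW,DiC,Yal}. The closest work is that of Radchenko--Wheeler, who prove that Stark--Shintani invariants are algebraic and build near-group categories from them, and its sequel on the centers of those categories \cite{RW,GRW}. We go in the opposite direction, from categories to class fields, and use no special function.

The first step of the proof adapts Zelevinsky's treatment of $GL_n(\mathbb F_q)$ and Gelfand's multiplicity-one argument \cite{Zel}. It gives cuspidal objects but no torus to label them. The main new steps are the construction of that torus from fusion coefficients and the construction of its integral models. The first resembles Weil's group chunk argument and the theorem of Muzychuk--Ponomarenko on pseudocyclic schemes \cite{MP}. The final passage from local information to reciprocity follows the pattern of complex multiplication \cite{ST}.

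\medskip\noindent
After the preliminaries, Section~\ref{sec:hopf} introduces cuspidal objects and Section~\ref{sec:integrality} proves the integrality statements. Sections~\ref{sec:group} and~\ref{sec:forms} construct the groups and their quadratic forms. Section~\ref{sec:galois} determines the Galois action and completes the proofs. Examples and further questions follow.

\section{Tensor-categorical preliminaries}

\subsection{Conventions}
We fix $\overline K\subset\CC$. By \cite[Theorems~1.3 and~1.5, Corollary~1.6]{HL2}, there is a unitarizable fusion category $\cC_n$ with simple objects $X_w$, $w\in\mathfrak S_n$, in which each $X_s$ generates a marked copy of $\Fib$, and
\[
 X_sX_w\cong X_{sw}\quad(sw>w),\qquad X_sX_w\cong X_{sw}\oplus X_w\quad(sw<w).
\]
It is unique up to marked equivalence, and the same holds for products of symmetric groups. Thus a parabolic subcategory $\cC_J$ is a Deligne product of smaller $\cC_m$. We put $\cC_0=\cC_1=\mathrm{Vec}$.

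We use the usual facts on modular data \cite{BK}. The matrix $\sS$ is symmetric and unitary, $\sS^2=(\sS\sT)^3$ is duality, and the twists are roots of unity. The bilinear form $\langle\ ,\ \rangle$ makes the simple objects orthonormal. For a simple object $U$ put
\[
 \delta(U)=\langle\sS\one,U\rangle=\dim U/\dim\cC_n,\qquad
 \omega_U(Y)=\langle\sS Y,U\rangle/\delta(U).
\]
By Verlinde's formula, $\omega_U$ is a character of the fusion ring, so its values are algebraic integers.

For a prime $\ell$, let $n(\ell)$ be the least $n$ with $\ell\mid t_n$. It is the order of $q$ modulo any prime above $\ell$. We have $n(5)=2$. Otherwise $n(\ell)\ge3$, and $n(\ell)$ divides $\ell-1$ or $\ell+1$ according as $\ell$ is split or inert in $K$. Also $\ell\mid t_n$ only if $n(\ell)\mid n$, and
\begin{equation}\label{eq:lte}
 v_\ell(t_{kn(\ell)})=v_\ell(t_{n(\ell)})+2v_\ell(k).
\end{equation}
By Carmichael's theorem on Fibonacci numbers \cite{Car}, every large integer is $n(\ell)$ for some $\ell$.

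\subsection{An integral form}
We use the gauge in which the nonscalar associator of $\Fib$ is $\left(\begin{smallmatrix}\ph^{-1}&\ph^{-1}\\1&-\ph^{-1}\end{smallmatrix}\right)\in GL_2(O)$. Cups, caps and trivalent vertices in this gauge will be called Fibonacci morphisms.

Suppose $sw=wt>w$ with $s,t$ simple. Then $X_w$ and $X_{sw}$ span an invertible $\Fib$-bimodule category. By \cite[Lemma~2.3]{HL1} there is exactly one isomorphism $\beta_w:X_sX_w\to X_wX_t$ through which the Fibonacci morphisms pass. By uniqueness, it is natural in $X_w$ and compatible with factorizations of $w$ into elements of the same kind. In rank two it gives the \emph{braid isomorphisms}. Opposite braid isomorphisms are mutually inverse. This is clear in $\Fib\boxtimes\Fib$, and in type $A_2$ it is the equality $\omega_U=\sigma_U=1$ of \cite[Appendix~A]{HL1}.

\begin{lemma}\label{lem:integral}
\begin{enumerate}
\item All composites of braid isomorphisms between two reduced words of one element coincide. Each $\beta_w$ is such a composite.
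\item The braid isomorphisms and Fibonacci morphisms generate a rigid monoidal $O$-linear form of $\cC_n$. In it, every word is a direct sum of objects $X_w$, and $\End(X_w)=O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Loops of braid moves are generated by commuting squares and by one loop for each parabolic subgroup of rank three \cite[Theorem~2.17]{Ron}. Each of the latter expresses the naturality of some $\beta_w$ with respect to two reduced words for $w$. In types $A_1^3$ and $A_1\times A_2$, take for $s$ an isolated generator and for $w$ the longest element in the other two. In type $A_3$, take $s=t=s_2$ and $w=(s_1s_2)s_3(s_2s_1)=(s_3s_2)s_1(s_2s_3)$. The second assertion holds because any $w$ with $sw=wt>w$ is a reduced product of rank-two elements of this kind \cite{BrH}.

(ii) Consider the additive $O$-linear category on the objects $X_w$ with $\End(X_w)=O$ and no other morphisms. The isomorphisms of (i) and the splitting $X_sX_s\cong\one\oplus X_s$ lift left and right multiplication by $X_s$ to this category. Compare $(X_sX_w)X_t$ with $X_s(X_wX_t)$. If the double coset $\langle s\rangle w\langle t\rangle$ has four elements, the comparison is a permutation matrix. If it has two, the comparison is an associator of $\Fib$, by (i). Both are invertible over $O$. Hence a word receives the same $O$-structure whether it is built from the left or from the right. The morphisms preserving these structures are therefore closed under tensoring on both sides. They contain the stated generators and are generated by them.
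\end{proof}

A marked equivalence preserves these generators. In particular, marked equivalences between parabolic subcategories are unique up to isomorphism.

\subsection{The tube algebra}
Let $\TT=\bigoplus_{u,v,w}\Hom(X_wX_u,X_vX_w)$ be the tube algebra of the integral form, and let $1_v$ be the idempotent of $X_v$. Thus $\cG_n=1_c\TT1_c$. We use the following standard facts \cite{Izu,Mug,Kir}.
\begin{enumerate}
\item The modules over $\TT\otimes\CC$ are the objects $U$ of $\cZ_n$, with $\dim1_vU=\dim\Hom(X_v,U)$. The module generated by $1_v$ is the induced object $I(X_v)$.
\item The categorical trace of the component $w=1$ is $\tau=\sum_U\delta(U)\tr(\,\cdot\,|U)$.
\item The map $\alpha\mapsto[\alpha]=\sum_U\tr(\alpha|U)\,U$ identifies the cocenter of $\TT\otimes\CC$, which is the skein space of the torus, with $K_0(\cZ_n)\otimes\CC$. The mapping class group acts by $\sS$ and $\sT$. The matrix $\sS$ is the quarter turn of a morphism $X_wX_v\to X_vX_w$.
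\end{enumerate}
The dimensions of the $X_w$ are units, so $\tau(\alpha\alpha')$ is a perfect pairing on $\TT$ over $O$. By (iii), the $O$-module $\cL=[\TT]$ is stable under $\sS^{\pm1}$. Its elements have algebraic integer coordinates. Since the skein space and the mapping class group action are defined over $K$,
\begin{equation}\label{eq:equivariance}
 \sigma(\sS_{UV})=\sS_{\sigma U,\sigma V},\qquad\sigma(\sT_{UU})=\sT_{\sigma U,\sigma U}\qquad(\sigma\in G_K).
\end{equation}
Finally, $1_1\TT1_1\otimes\CC$ is the Hecke algebra $K_0(\cC_n)\otimes\CC$. Its irreducible characters $\chi$ index the constituents $U_\chi$ of $I(\one)$. Turning the loop $X$ gives
\begin{equation}\label{eq:SI}
 \sS I(X)=\sum_\chi\chi(X)\,U_\chi .
\end{equation}

\begin{lemma}\label{lem:shift}
Each module $\TT1_w$ is a direct sum of modules $\TT1_v$, where $v=c$ or $v$ lies in a proper parabolic subgroup.
\end{lemma}

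\begin{proof}
The words $XY$ and $YX$ give isomorphic modules. So a cyclic shift preserving the length does not change the module. If $w=sw's$ is reduced, the module is that of $X_{w'}X_sX_s$, a sum of shorter elements. By \cite[Theorem~3.2.9]{GP} these steps lead to elements of minimal length in their conjugacy classes. In $\mathfrak S_n$ such an element lies in a proper parabolic subgroup or is a Coxeter element. All Coxeter elements are cyclic shifts of $c$.
\end{proof}

\section{Parabolic induction and cuspidal objects}\label{sec:hopf}

\subsection{The Hopf algebra}
Induction along the inclusion of tube algebras gives a map $\Ind_J:K_0(Z(\cC_J))\to K_0(\cZ_n)$ with nonnegative integer matrix. Let $\Res_J$ be its transpose. The map $\Ind_J$ is induced by the inclusion on skein spaces, so it commutes with $\sS$ and $\sT$. By unitarity, so does $\Res_J$.

\begin{lemma}[Mackey formula]
We have
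\[
 \Res_{J'}\Ind_J=\sum_d\Ind^{J'}_{dLd^{-1}}\circ\operatorname{ad}_d\circ\Res^J_L,
\]
where $d$ runs over the minimal representatives of $W_{J'}\backslash\mathfrak S_n/W_J$ and $L=J\cap d^{-1}J'd$.
\end{lemma}

\begin{proof}
Consider a tube morphism $X_wX\to X'X_w$ with $X\in\cC_J$ and $X'\in\cC_{J'}$. Write $w=adb$ reduced, with $a\in W_{J'}$ and $b\in W_J$. Bending strands gives a morphism $X_d(X_bXX_b^*)\to(X_a^*X'X_a)X_d$. It is a sum of composites through morphisms $X_dX_x\to X_yX_d$ with $x\in W_J$ and $y\in W_{J'}$. Both objects are simple. So such a morphism vanishes unless $x\in W_L$ and $y=dxd^{-1}$, and then it is a multiple of the isomorphism in Lemma~\ref{lem:integral}(i). That isomorphism is natural for morphisms of $\cC_L$. Hence the bimodule of the left side is a quotient of the bimodule of the right side, and the left matrix is entrywise at most the right one.

Pair both matrices on each side with $\sS\one$, whose entries are positive. All the maps commute with $\sS$, so we may replace $\sS\one$ by $\one$. On the left we obtain the intertwining number of two induced trivial Hecke modules, which is the number of double cosets. On the right each $d$ contributes $1$. So the matrices are equal.
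\end{proof}

Thus $R$ is a connected graded Hopf algebra whose product and coproduct have nonnegative, mutually transposed structure constants. By Zelevinsky's theorem \cite[Sections~2 and~3]{Zel}, it is a tensor product of copies of the ring of symmetric functions, one for each cuspidal object. The simple objects are the products $\prod_fs_{\lambda(f)}[f]$. For each $f$ the labelling is unique up to transposing all partitions. Both $\sS$ and $\sT$ are Hopf algebra automorphisms. We write $\otimes$ for the fusion product, to distinguish it from the product of $R$.

\subsection{Multiplicity one}

\begin{lemma}\label{lem:gelfand}
The algebra $\cG_n$ is commutative.
\end{lemma}

\begin{proof}
Let $\vartheta$ be duality followed by the marked equivalence $s_i\mapsto s_{n-i}$. It is an involution that reverses composition and tensor products, and it takes braid isomorphisms to braid isomorphisms. So, with the identifications of Lemma~\ref{lem:integral}(i), $\vartheta X_w=X_{w^\dagger}$, where $w^\dagger=w_0w^{-1}w_0$. Since $c^\dagger=c$, it induces an anti-automorphism of $\cG_n$. We show that this is the identity.

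Distinct subwords of $c$ give distinct elements, so $X_wX_c$ and $X_cX_w$ are multiplicity free. Let $X_u$ be a common constituent and let $\alpha:X_wX_c\to X_u$ be nonzero. If $w^\dagger=w$ and $u^\dagger=u$, then $\vartheta(\alpha)\alpha$ spans the corresponding component of $\cG_n$ and is fixed by $\vartheta$. It remains to prove these two equalities.

The constituents of products are those of the Bruhat decomposition of $GL_n(\CC)$. So there are flags $B,B',B'',B'''$ such that $(B,B')$ and $(B'',B''')$ have position $c$, the pairs $(B,B'')$ and $(B',B''')$ have position $w$, and $(B,B''')$ has position $u$. Choose $g$ with $gB=B'$ and $gB''=B'''$. A flag in position $c$ with its image under $g$ has the form $(\operatorname{span}(v,g_1v,\dots,g_1^{i-1}v))_i$ with $v$ cyclic, where $g_1$ is $g$ or $g^{-1}$ according to conventions \cite[Section~2.2]{DL}. Hence both $B''$ and $B'''=gB''$ have the form $hB$ with $h\in\CC[g]^\times$.

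Identify $\CC^n$ with $\CC[t]/(\chi_{g_1})$ so that $B$ is the degree filtration. The coefficient of $t^{n-1}$ in a product is a nondegenerate symmetric form. For this form $B^\perp=B$ and $h$ is self-adjoint, so $(hB)^\perp=h^{-1}B$. Therefore the position $x$ of $(B,hB)$ satisfies $w_0xw_0=x^{-1}$.
\end{proof}

\subsection{The cuspidal $S$-matrix}
Let $\cX$ be the set of cuspidal objects and $\cX_n=\{f:d_f\mid n\}$. The elements $p_{n,f}=p_{n/d_f}[f]$, $f\in\cX_n$, form an orthogonal basis of the primitive elements of degree $n$, and $\langle p_{n,f},p_{n,f}\rangle=n/d_f$.

Let $\oo$ be the unique cuspidal object of degree one. Its series consists of the $U_\chi$. Label it so that the unit of $\cZ_n$ is $\one_n=s_{(1^n)}[\oo]$, and put $\St_n=s_{(n)}[\oo]$. For hooks $(a|j)=(a+1,1^j)$ we recall the identity
\begin{equation}\label{eq:hook}
 \sum_{a+j=m-1}(-1)^jz^{a-j}s_{(a|j)}=\frac{s_{(m)}\big|_{p_k\mapsto(z^k-z^{-k})p_k}}{z-z^{-1}}.
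\end{equation}

Put $\Gamma=\sum_nI(X_c)$, with constant term $1$. The value $\chi(X_c)$ is $(-1)^j\ph^{n-1-2j}$ for the $j$-th exterior power of the reflection representation, and zero for the other characters \cite{Ram}. Since $\ph-\ph^{-1}=1$, formulas \eqref{eq:SI} and \eqref{eq:hook} give
\[
 \sS\Gamma=\exp\sum_n\frac{(-1)^{n-1}\{n\}}n\,p_{n,\oo}.
\]
Hence $\Gamma$ is group-like, and $\langle\Gamma,\cdot\,\rangle$ is a ring homomorphism. By Lemma~\ref{lem:gelfand} its values on simple objects are $0$ or $1$. By Lemma~\ref{lem:shift} its value on each cuspidal $f$ is $1$. Expanding $f^k$ shows that it is supported on the rows or on the columns in the series of $f$. We choose the labels so that it is supported on the rows. This agrees with the choice for $\oo$. Then $\log\Gamma=\sum_n\frac1n\sum_{f\in\cX_n}d_fp_{n,f}$, and so
\begin{equation}\label{eq:Spi}
 \sS\sum_{f\in\cX_n}d_fp_{n,f}=(-1)^{n-1}\{n\}\,p_{n,\oo}.
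\end{equation}
Comparing norms gives $\sum_{f\in\cX_n}d_f=t_n$. Let $\Av_n$ denote the average over $\cX_n$ with weights $d_f/t_n$. The total weight $\epsilon_n$ of the elements of degree less than $n$ is $O(n\ph^{-n})$.

Duality $\sS^2$ fixes $\oo$ and the units. Hence it fixes the series of $\oo$, and therefore $\Gamma$. Define $\kappa_n$ by
\begin{equation}\label{eq:kappa}
 \sS p_{n,f}=\frac{(-1)^{n-1}}{\{n\}}\sum_{e\in\cX_n}d_e\,\kappa_n(f,e)\,p_{n,e},
\end{equation}
and write $\kappa_n(f)$ for the function $\kappa_n(f,\cdot)$. From \eqref{eq:Spi} and the properties of $\sS$ we see that $\kappa_n$ is symmetric and
\begin{equation}\label{eq:orth}
 \kappa_n(\oo)=1,\qquad\kappa_n(f^*)=\overline{\kappa_n(f)},\qquad
 \Av_n\bigl[\kappa_n(f)\overline{\kappa_n(g)}\bigr]=\delta_{fg}/d_f .
\end{equation}
Apply $\sS$ to the series $\sum\one_n$ and $\sum\St_n$. We find that $\delta$ and $\delta'(U)=\langle\sS\St_n,U\rangle$ are the ring homomorphisms with
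\[
 \delta(p_{n,e})=1/\{n\},\qquad\delta'(p_{n,e})=(-1)^{n-1}/\{n\}.
\]
So on the series of $e$, the map $\delta$ is the specialization at $(v^{-1},v^{-3},\dots)$, where $v=\ph^{d_e}$. If $\ct$ denotes content and $h(\square)$ hook length, then
\begin{equation}\label{eq:dim}
 \delta(s_\lambda[e])=\prod_{\square\in\lambda}\frac{v^{\ct(\square)}}{v^{h(\square)}-v^{-h(\square)}},\qquad
 \delta'(s_\lambda[e])=(-1)^{(d_e+1)|\lambda|}\delta(s_{\lambda'}[e]).
\end{equation}

\section{Fusion coefficients and integrality}\label{sec:integrality}

Fusion coefficients of cuspidal objects are large, and the group law that we seek is a small correction to them. We isolate it by passing to a highly divisible degree $N$.

\subsection{A family of virtual objects}
Write $Y^\perp$ for the adjoint of multiplication by $Y$ in $R$. For $Y\in R$ of degree $d$ put
\[
 W_Y=\sum_{r\le\min(d,N)}\one_{N-r}\cdot\one_{d-r}^\perp(\St_d\otimes Y)\ \in\ K_0(\cZ_N).
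\]

\begin{proposition}
For $U=\prod_es_{\lambda(e)}[e]$ in $\cZ_N$, the map $Y\mapsto\omega_U(W_Y)$ is the ring homomorphism with
\begin{equation}\label{eq:wilson}
 p_{r,f}\longmapsto\delta_{f\oo}+\sum_{e\in\cX_r}d_e\,\kappa_r(f,e)\sum_{\square\in\lambda(e)}\ph^{-2r\ct(\square)}.
\end{equation}
\end{proposition}

\begin{proof}
By linearity we may suppose that $\sS Y=\prod_es_{\mu(e)}[e]$. Then $\sS(\St\otimes Y)$ is $\sS Y$ multiplied by $\delta'(\sS Y)/\delta(\sS Y)$. Therefore $\langle\sS W_Y,U\rangle$ is the product over $e$ of
\[
 \frac{\delta'(s_\mu)}{\delta(s_\mu)}\sum_\nu\delta(s_{\mu/\nu})\,\delta(s_{\lambda/\nu}).
\]
The two expressions for the colored Hopf link, or two-leg topological vertex \cite{ORV,Zhou}, give the identity
\[
 \frac{\delta(s_{\mu'})}{\delta(s_\mu)}\sum_\nu\delta(s_{\mu/\nu})\,\delta(s_{\lambda/\nu})
 =\delta(s_\lambda)\,s_{\mu'}\bigl(v^{2\lambda'_1-1},v^{2\lambda'_2-3},\dots\bigr).
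\]
With \eqref{eq:dim}, this shows that $\omega_U(W_Y)$ is the value at $\sS Y$ of the ring homomorphism
\[
 p_{r,e}\longmapsto(-1)^{r-1}\Bigl(\{r\}^{-1}+\{r\}\sum_{\square\in\lambda(e)}\ph^{-2r\ct(\square)}\Bigr).
\]
Now use \eqref{eq:kappa} and \eqref{eq:orth}.
\end{proof}

\subsection{Two integrality statements}

\begin{lemma}\label{lem:rational}
The average over $\cX_d$ of any product of functions $\kappa_n(f)$, with $d\mid n$, is rational.
\end{lemma}

\begin{proof}
For $\sigma\in\operatorname{Aut}(\CC)$, the matrix $\sigma(\sS)\sS^{-1}$ is a signed permutation \cite{CG}. It is also a Hopf algebra automorphism. So it permutes the cuspidal objects up to sign, and permutes the $p_{n,e}$ accordingly, up to sign. Hence $\sigma\kappa_n(f,e)=\pm\kappa_n(f,e')$, where $e\mapsto e'$ is a degree-preserving permutation independent of $n$ and $f$, and the sign is independent of $f$. Taking $f=\oo$ shows that the sign is $+$.
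\end{proof}

\begin{proposition}\label{prop:integers}
Given $d$, let $N$ be sufficiently divisible. For $f\in\cX_d\setminus\{\oo\}$ and cuspidal objects $F,G$ of degree $N$, the following are integers:
\[
 d_f\Av_d\bigl[\kappa_d(f)\overline{\kappa_N(F)}\bigr],\qquad
 d\,d_f\Av_d\bigl[\kappa_d(f)\kappa_N(G)\overline{\kappa_N(F)}\bigr].
\]
\end{proposition}

\begin{proof}
The vector $\sS F$ is supported on the hooks $U=s_{(a|j)}[e]$ with $m=a+j+1=N/d_e$. Its coefficient there is $(-1)^{N-1+j}d_e\kappa_N(F,e)/\{N\}$. Since $\delta(F)=1/\{N\}$, the number $d_e\kappa_N(F,e)=\pm\omega_F(s_{(m)}[e])$ is an algebraic integer.

Put $z=\ph^N$ and $Y=s_{(d/d_f)}[f]$. For such a hook, the value \eqref{eq:wilson} is zero unless $d_e\mid r$, and then it is
\[
 d_e\kappa_r(f,e)\,\ph^{r(j-a)}\,\frac{z^{r/d_e}-z^{-r/d_e}}{\{r\}}.
\]
Expand $Y$ in power sums. We see that $\omega_U(W_Y)=0$ unless $e\in\cX_d$, and that then
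\[
 \omega_U(W_Y)=\ph^{d(j-a)}(z-z^{-1})P_e(z).
\]
Here $P_e$ is a Laurent polynomial with algebraic coefficients, independent of $N$. Only the term $(d_f/d)\,p_{d,f}$ of $Y$ contributes to $P_e(1)$, so $P_e(1)=d_f\kappa_d(f,e)/\{d\}$.

Put $k=d/d_e$ and $v=\ph^{d_e}$. Then $\sum_j\ph^{d(j-a)}=(z^k-z^{-k})/\{d\}$. By \eqref{eq:hook},
\[
 \sum_j(-1)^j\ph^{d(j-a)}\delta'(s_{(a|j)}[e])
 =\frac{(-1)^{N-1}}{\{d\}}\,s_{(m)}(v^{k-1},v^{k-3},\dots,v^{1-k}).
\]
Verlinde's formula therefore gives two integers:
\begin{align*}
 \langle W_Y\otimes\St_N,F\rangle&=\frac1{\{d\}}\sum_{e\in\cX_d}d_e\overline{\kappa_N(F,e)}\,P_e(z)\prod_{i=1}^{k-1}\frac{zv^i-z^{-1}v^{-i}}{v^i-v^{-i}},\\
 \langle W_Y\otimes G,F\rangle&=\frac1{\{d\}}\sum_{e\in\cX_d}d_e^2\,\kappa_N(G,e)\overline{\kappa_N(F,e)}\,P_e(z)\,\frac{z^k-z^{-k}}{z-z^{-1}}.
\end{align*}
Each right side is a combination, with algebraic integer coefficients, of finitely many Laurent polynomials in $z$ that do not depend on $N$. For sufficiently divisible $N$, the unit $z$ is congruent to $1$ modulo all their denominators. Replacing $z$ by $1$ in these polynomials then changes the sums by algebraic integers. The resulting values are the two numbers in the statement. They are rational by Lemma~\ref{lem:rational}.
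\end{proof}

\subsection{The algebra of cuspidal objects}
Identify $f\in\cX_n$ with the function $d_f\kappa_n(f)$ on $\cX_n$, and write $*$ for the pointwise product. This gives a commutative algebra with basis $\cX_n$, say $f*g=\sum_hc^h_{fg}h$. The basis is orthogonal for $\Av_n$, the squared norm of $f$ is $d_f$, and multiplication by $f^*$ is adjoint to multiplication by $f$. Evaluation at $\oo$ is the degree map $f\mapsto d_f$.

\begin{proposition}\label{prop:table}
Let $d\mid n$ and put $\Sigma=\sum_{a\in\cX_d}a$.
\begin{enumerate}
\item There is a weight-preserving map $\nu:\cX_n\to\cX_d$ with $\kappa_n(f)|_{\cX_d}=\kappa_d(\nu f)$. In particular, $\cX_d$ spans a subalgebra with the same structure constants.
\item We have $c^h_{fg}\in(d_g/n)\Z$.
\item Fix $d$ and $r$, and choose $f_1,\dots,f_r\in\cX_n$ independently according to their weights. With probability tending to $1$ as $n\to\infty$, each $f_i$ has degree $n$, and $f_1*\dots*f_r*\Sigma$ is a sum of $t_dn^{r-1}$ distinct elements of degree $n$.
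\item All $c^h_{fg}$ are nonnegative.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $F\in\cX_N$ write $\kappa_N(F)|_{\cX_d}=\sum_fL(F,f)\kappa_d(f)$. The coefficients are rational by Lemma~\ref{lem:rational}, and their sum is $1$. By Proposition~\ref{prop:integers} they are integers when $d_F=N$ and $N$ is sufficiently divisible. By \eqref{eq:orth}, the averages over $F$ of $L(F,f)$ and of $L(F,f)^2$ both equal $d_f/t_d$. Now $L^2-L\ge-1/4$ always, and $L^2-L\ge2$ for integers other than $0$ and $1$. So, outside a set of $F$ of weight $O(\epsilon_N)$, the restriction is a single function $\kappa_d(f)$. By the Cauchy--Schwarz inequality, each $f$ occurs with weight tending to $d_f/t_d$.

Apply this to both $d$ and $n$. Every $\kappa_n(f)$ is the restriction of some $\kappa_N(F)$ whose restriction to $\cX_d$ is some $\kappa_d(f')$. This defines $\nu$. It preserves weights by \eqref{eq:orth}. By symmetry, $\kappa_n(a)=\kappa_d(a)\circ\nu$ for $a\in\cX_d$, which gives the last assertion.

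(ii) We have $c^h_{fg}=d_fd_g\Av_n[\kappa_n(f)\kappa_n(g)\overline{\kappa_n(h)}]$. The case $f=\oo$ is clear. Otherwise, lift $g$ and $h$ to degree $N$ as in (i) and use the second integer of Proposition~\ref{prop:integers}.

(iii) Write $n^r\kappa_n(f_1)\cdots\kappa_n(f_r)\Sigma=\sum_hm_hh$. Then $\sum_hd_hm_h=t_dn^r$. If all $f_i$ have degree $n$, the $m_h$ are integers by (ii). The function $\Sigma$ is $t_d$ times the indicator of $\nu^{-1}(\oo)$, a set of weight $1/t_d$. So \eqref{eq:orth} gives the bounds
\[
 \mathbb E\sum_hd_hm_h^2\le t_dn^r+t_d^2n^{2r}\epsilon_n,\qquad
 \mathbb E\,d_hm_h^2\le t_d^2n^{2r}/t_n .
\]
On the event that all $f_i$ have degree $n$, the sums $\sum_hd_hm_h(m_h-1)$ and $\sum_{d_h<n}d_hm_h^2$ are nonnegative integers. By these bounds, their expectations on this event tend to zero.

(iv) Let $f,g\in\cX_d$. By (i) and (iii) with $\Sigma=\oo$, they have lifts $F,G$ in some $\cX_n$ for which $F*G$ has nonnegative coefficients. Restrict this identity to $\cX_d$.
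\end{proof}

\section{Reconstruction of the group law}\label{sec:group}

A \emph{realization} of $\cX_d$ is an abelian group $A$ with a label map $\pi:A\to\cX_d$ such that $|\pi^{-1}(f)|=d_f$ and $f\mapsto\sum_{\pi x=f}x$ is a unital algebra homomorphism to $\CC A$. A realization of $\cX_n$ restricts to a realization of $\cX_d$ when $d\mid n$.

\begin{proposition}\label{prop:realization}
Each $\cX_d$ has a realization whose label-preserving automorphisms act transitively on every fiber. For all large multiples $n$ of $d$, every realization of $\cX_n$ restricts to one isomorphic to it.
\end{proposition}

\begin{proof}
Let $n$ be a large multiple of $d$. Choose $f,g,u,w\in\cX_n$ so that Proposition~\ref{prop:table}(iii) holds for every subfamily with at most three members.

\emph{Cosets.} Multiplication by $\Sigma/t_d$ is a self-adjoint idempotent with nonnegative matrix. It is therefore a direct sum of positive blocks of rank one, which we call cosets. The coset $[f]$ has $t_d$ elements, and $f'*\Sigma$ is their sum for every $f'\in[f]$. By (ii) and (iv) of Proposition~\ref{prop:table}, for $f',f''\in[f]$ there is exactly one $a\in\cX_d$ such that $f''$ occurs in $f'*a$. Write $a=f''-f'$. Given $f'$ and $a$, there are $d_a$ such elements $f''$. The same applies to all the cosets below.

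\emph{Latin squares.} The sum $f*g*\Sigma$ consists of $n$ cosets. Let $P$ be one of them. For $f'\in[f]$ and $g'\in[g]$ we have $f'*g'*\Sigma=f*g*\Sigma$. So $f'*g'$ has exactly one constituent in $P$; call it $f'+_Pg'$. If $f''$ occurs in $f'*a$, then $f''+_Pg'$ occurs in $f'*g'*a$, hence in $(f'+_Pg')*a$. Thus
\begin{equation}\label{eq:difference}
 (f''+_Pg')-(f'+_Pg')=f''-f',
\end{equation}
and likewise in the second variable. In particular $+_P$ is bijective in each variable. For $g',g''\in[g]$ define a permutation $\alpha$ of $[f]$ by
\[
 \alpha f'+_Pg'=f'+_Pg''.
\]
These permutations generate a transitive group $A_P$.

\emph{Commutativity.} Let $P'$ be a coset in $f*u*\Sigma$, and identify cosets with their sums. Both $P*g^*$ and $P'*u^*$ contain $f$. By adjointness, $P*u$ and $P'*g$ contain a common coset $Q$. Let $\Phi(f',g',u')$ be the unique constituent of $f'*g'*u'$ in $Q$. It is injective in $f'$, by the argument for \eqref{eq:difference}. It depends on $(f',g')$ only through $f'+_Pg'$, and on $(f',u')$ only through $f'+_{P'}u'$. Let $\alpha$ come from $(g',g'')$ and $\alpha'$ from $(u',u'')$. Then
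\[
 \Phi(\alpha\alpha'f',g',u')=\Phi(f',g'',u'')=\Phi(\alpha'\alpha f',g',u').
\]
So $A_P$ and $A_{P'}$ commute. Using $w$ as well, we obtain three pairwise commuting transitive groups. The centralizer of a transitive group is semiregular. Hence all three are the same regular abelian group $A$, and $A$ does not depend on $P$.

Every element $\alpha\in A$ comes from some pair $(g',g'')$. By \eqref{eq:difference}, the label $\pi\alpha=\alpha f'-f'=g''-g'$ is independent of $f'$. Multiplication by $a$ acts on the span of $[f]$ as $\sum_{\pi\alpha=a}\alpha$. So $(A,\pi)$ is a realization.

\emph{Automorphisms.} In the same way, $[g]$ carries a realization $(A',\pi')$. The groups $A$ and $A'$ act on $P$ through the two variables of $+_P$. The actions are well defined because the groups are abelian. They are regular and commute, so they coincide. This gives a label-preserving isomorphism $\iota_P:A\to A'$. Suppose $\pi\alpha=\pi'\alpha'$. Then $(\alpha f)*f^*$ and $(\alpha'g)*g^*$ have a common constituent, and hence so do $(\alpha f)*g$ and $f*(\alpha'g)$. If it lies in $P$, then $\iota_P\alpha=\alpha'$. So the automorphisms $\iota_{P_1}^{-1}\iota_{P_2}$ act transitively on each fiber.

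\emph{Uniqueness.} Take any realization of $\cX_n$, with subgroup $A_0$ over $\cX_d$, and choose $x,y$ labelled $f,g$. The label map sends $x+A_0$, $y+A_0$ and $x+y+A_0$ bijectively onto $[f]$, $[g]$ and some coset $P$. Under these bijections $+_P$ is addition. Hence $A_0\cong A$ as labelled groups.

There are finitely many labelled groups for each $d$. By compactness we may choose the realizations just constructed compatibly for all $d$. The uniqueness statement then identifies each of them with the group $A$ attached to any large $n$.
\end{proof}

Let $(E,\pi)$ be the union of these compatible realizations. From now on $E_n$ denotes $\pi^{-1}(\cX_n)$. We identify $E$ with $K/O$ in Section~\ref{sec:galois}. Let $H$ be the profinite group of label-preserving automorphisms of $E$. By compactness again, its orbits are the fibers of $\pi$. By uniqueness and compactness, every permutation of $\cX$ that preserves degrees and structure constants lifts to an automorphism of $E$, uniquely modulo $H$.

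\begin{lemma}
The group $H$ is isomorphic to $\widehat\Z$. If $\gamma$ is a topological generator, then $E_n=\ker(\gamma^n-1)$.
\end{lemma}

\begin{proof}
Let $H_n$ be the image of $H$ in $\operatorname{Aut}(E_n)$, with $n$ large. For most pairs $x,y\in E_n$, the set $Hx+Hy$ consists of $n^2$ distinct sums, in orbits of size $n$. Then the stabilizer of $x+y$ has index $n$ and fixes $x$ and $y$. So $x$ and $y$ have the same stabilizer. For some $x$ this holds with more than half of all $y$, and these generate $E_n$. Hence $|H_n|=n$.

Choose $\ell$ with $n(\ell)=n$. The nonzero $\ell$-torsion points of $E_n$ lie in no smaller $E_d$, so $H_n$ acts freely on them. If $n$ is a large power of a prime $p$, then $H_n$ is therefore cyclic or generalized quaternion. It is also a proper quotient of $H_{pn}$. A proper quotient of a generalized quaternion group of order at least four is neither cyclic nor generalized quaternion. So $H_{pn}$, and hence $H_n$, is cyclic. If $n$ is a product of large powers of distinct primes, then $H_n$ maps onto the product of the corresponding cyclic groups, which has the same order. Such $n$ are cofinal, so $H\cong\widehat\Z$. Finally, $E_n$ consists of the points whose orbit size divides $n$.
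\end{proof}

Call a point of $E_n$ \emph{free} if its orbit has size $n$.

\begin{lemma}\label{lem:rigid}
Fix a prime $\ell$. Let $n$ be large, and let $A'$ be $E_n$ or its prime-to-$\ell$ part. An automorphism $\alpha$ of $A'$ with $\alpha x\in Hx$ for all free $x$ is induced by an element of $H$.
\end{lemma}

\begin{proof}
By \eqref{eq:lte}, the proportion of points of $A'$ that are not free is exponentially small in $n$. Some $\ker(\alpha-\gamma^i)$ has at least $|A'|/2n$ elements, and we may assume $i=0$. Let $y\in A'$. For each $k\not\equiv0\pmod n$, the solutions $x$ of $x+\alpha y=\gamma^k(x+y)$ lie in one coset of $\ker(\gamma^k-1)$. So there is $x$ with $\alpha x=x$ that solves none of these equations and has $x+y$ free. Then $\alpha(x+y)=x+y$, and $\alpha y=y$.
\end{proof}

\section{Twists and quadratic forms}\label{sec:forms}

For $x\in E_n$ with label $f$, put $p_n(x)=p_{n,f}$ and let $\theta_n(x)$ be the $(n/d_f)$-th power of the twist of $f$. Then $\sT p_n(x)=\theta_n(x)p_n(x)$ and $\theta_{kn}|_{E_n}=\theta_n^k$. The function $\theta_n$ is even and $H$-invariant. Put $b_n(x,y)=\theta_n(x+y)/\theta_n(x)\theta_n(y)$.

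The relation $\sS\sT\sS=\sT^{-1}\sS\sT^{-1}$ on primitive elements reads
\[
 \{n\}\Av_n\bigl[\kappa_n(f)\kappa_n(g)\theta_n\bigr]=(-1)^{n-1}\frac{\kappa_n(f,g)}{\theta_n(f)\theta_n(g)}.
\]
The case $f=g=\oo$ is the Gauss sum in \eqref{eq:theta}. Expand $\kappa_n(f)\kappa_n(g)$ in the basis and apply the case $g=\oo$ to each term. This gives
\begin{equation}\label{eq:balance}
 \kappa_n(\pi x,\pi y)=\frac1n\sum_{i\in\Z/n}b_n(x,\gamma^iy)^{-1}.
\end{equation}

\begin{proposition}\label{prop:quadratic}
Each $\theta_d$ is a nondegenerate quadratic form on $E_d$. Hence \eqref{eq:ST} holds.
\end{proposition}

\begin{proof}
The algebra of $\cX_n$ is $(\CC E_n)^H$. So for each $y$ there is a character $\xi$ of $E_n$, unique up to $H$, with
\begin{equation}\label{eq:xi}
 \kappa_n(\pi x,\pi y)=\frac1n\sum_i\xi(\gamma^ix).
\end{equation}
By symmetry of $\kappa_n$ and \eqref{eq:orth}, labelling $\xi$ by $\pi y$ makes the character group a realization of $\cX_n$. So $H$-stable subgroups of $E_n$ correspond to $H$-stable subgroups of characters of the same order. In particular, the primary decompositions correspond. If $x$ and $y$ have coprime orders, then $\kappa_n(\pi x,\pi y)=1$, and \eqref{eq:balance} forces $b_n(x,y)=1$.

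Let $Q$ be a common multiple of $t_d$ and of the orders of the values of $\theta_d$. By the Chinese remainder theorem, choose a large $k$ prime to $Q$ such that, for $n=dk$, the four numbers $n\pm1$ and $2n\pm1$ are composite. Choose a prime $p$ with $n(p)=n$. Then $p\equiv\pm1\pmod n$, so $p>2n+1$, and we may assume $p\nmid Q$.

Fix $y\in E_d$ and a nonzero $y'$ in the $p$-part of $E_n$. Let $\xi$ be attached to $y+y'$. It is nontrivial on the $p$-part. We claim that some $x'$ in the $p$-part has the $n$ values $\xi(\gamma^ix')$ pairwise distinct. The eigenvalues of $\gamma$ on the $p$-part are primitive $n$-th roots of unity. If $n\mid p-1$, take an eigenvector $x'$ with $\xi(x')$ of order $p$. If $n\mid p+1$, take a cyclic submodule of an isotypic component on which $\xi$ has order $p$. There $\xi$ factors through $\mathbb F_{p^2}$, and can be written as $a\mapsto\zeta_p^{\operatorname{Tr}a}$. For $i\not\equiv j$ we have $\operatorname{Tr}(\gamma^ia)=\operatorname{Tr}(\gamma^ja)$ only if $\bar a/a=\gamma^{i+j}$. Since $n<p+1$, we can choose $a$ with $\bar a/a\notin\langle\gamma\rangle$. This proves the claim.

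For $x\in E_d$, compare \eqref{eq:balance} and \eqref{eq:xi} at $(x+x',y+y')$:
\[
 \sum_ib_d(x,\gamma^iy)^{-k}\,b_n(x',\gamma^iy')^{-1}=\sum_i\xi(\gamma^ix)\,\xi(\gamma^ix').
\]
Fewer than $p$ distinct roots of unity of $p$-power order are linearly independent over the field generated by roots of unity of order prime to $p$. Group the $2n$ terms by their $p$-parts. The $n$ terms on the right have distinct $p$-parts, so the two sides agree term by term. The matching does not depend on $x$. Thus $b_d(\cdot,y)^{-k}$ is a constant multiple of a character, and the constant is $1$ at $x=0$. Since $k$ is prime to $Q$, the function $b_d(\cdot,y)$ is a character.

So $\theta_d$ is a quadratic form. It is nondegenerate by \eqref{eq:balance} and \eqref{eq:orth}.
\end{proof}

\section{Integral models and the reciprocity law}\label{sec:galois}

\subsection{The Tate modules}

\begin{lemma}\label{lem:tate}
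For each prime $\ell$, the ring $\cD_\ell=\Z_\ell[\gamma]\subset\End(E[\ell^\infty])$ is the maximal order of a quadratic \'etale $\Q_\ell$-algebra, and $E[\ell^\infty]\cong(\cD_\ell\otimes\Q_\ell)/\cD_\ell$. Conjugation on $\cD_\ell$ sends $\gamma$ to $\gamma^{-1}$. This algebra is split exactly when $\ell$ splits in $K$.
\end{lemma}

\begin{proof}
For suitable $k$, the pairing $b_{kn}$ is trivial on $E_n\times E_n$. So $E_n\subset E_n^\perp=(\gamma^n-1)E_{kn}$. Applying this to all multiples of $n$ shows that $\gamma^n-1$ is surjective on $E$. Hence the Pontryagin dual $M$ of $E[\ell^\infty]$ has no nonzero finite submodule.

By \eqref{eq:lte}, $M$ is a compact module over the Iwasawa algebra of $\gamma^{n(\ell)}$, and its successive coinvariants have orders $\ell^{2j+\mathrm{const}}$. Iwasawa's growth formula \cite[Chapter~13]{Was} gives $\mu=0$ and $\lambda=2$. So $M\cong\Z_\ell^2$ and $v_\ell\det(\gamma^n-1)=v_\ell(t_n)$ for all $n$. In particular, no eigenvalue of $\gamma$ is a root of unity.

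The groups $E_n$ are equivariantly self-dual, so the set of eigenvalues is closed under inversion. Hence they are $\lambda$ and $\lambda^{-1}$, and $\lambda$ has order $n(\ell)$ in the residue field. If $\ell\ne5$, then $n(\ell)\ge3$. So $\cD_\ell$ is \'etale over $\Z_\ell$, and is split exactly when $n(\ell)\mid\ell-1$. If $\ell=5$, then $\gamma+1$ has trace and determinant equal and of valuation one. Its characteristic polynomial is Eisenstein. In all cases $\cD_\ell$ is maximal, and $M$ is free of rank one over it.
\end{proof}

The group $G_K$ preserves the structure of $R$ and the element $\Gamma$. So it permutes $\cX$, and $\sigma(s_\lambda[f])=s_\lambda[\sigma f]$. By \eqref{eq:equivariance} it preserves the rational numbers $c^h_{fg}$. Hence each $\sigma\in G_K$ lifts to an automorphism $\tilde\sigma$ of $E$, unique modulo $H$. The lift normalizes $H$ and satisfies
\begin{equation}\label{eq:galtheta}
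 \theta_n(\tilde\sigma x)=\sigma\theta_n(x).
\end{equation}
By Lemma~\ref{lem:rigid}, $\sigma\mapsto\tilde\sigma H$ is continuous.

\subsection{Group schemes in the tube algebra}
Let $\fl\mid\ell$ be a prime of $K$ with inertia group $I_\fl$. Let $V$ be the ring of integers in the completed maximal unramified extension of $K_\fl$.

\begin{proposition}\label{prop:flat}
Each $\sigma\in I_\fl$ has a unique lift that acts trivially on the prime-to-$\ell$ part of $E$. With the action by these lifts, each $E[\ell^j]$ is the generic fiber of a finite flat group scheme over $V$.
\end{proposition}

\begin{proof}
Let $\cO$ be the integral closure of $V$ in an algebraic closure of its fraction field, with maximal ideal $\mathfrak m$. Let $n$ be large, and write $E_n=A\oplus A'$, where $A$ is the $\ell$-part. For free $x\in A'$, let $B_x=\pi(x+A)$. This is a set of cuspidal objects of degree $n$, in bijection with $A$.

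\emph{Step 1: $B_x$ is a union of blocks of $\TT\otimes\cO$.} For $Y\in K_0(\cZ_n)$, consider the central element acting on each $U$ by $\omega_U(Y)$. Its $\tau$-pairing with $\alpha\in\TT$ is $\langle\sS[\alpha],Y\rangle$, which is integral because $\sS\cL=\cL$. So this element lies in $\TT\otimes\cO$, and $\omega_U(Y)$ modulo $\mathfrak m$ depends only on the block of $U$.

By \eqref{eq:ST}, the function $y\mapsto\omega_U(p_n(y))$ vanishes unless $U$ is a hook in the series of a single label $\pi x'$. In that case it equals
\[
 \pm\frac1{\{n\}\delta(U)}\sum_{x''\in Hx'}b_n(x'',y)^{-1}.
\]
The factor in front lies in $O$ by \eqref{eq:dim}, and is $\pm1$ if $U$ is cuspidal. Restrict to $y\in A'$. The characters of $A'$ are linearly independent modulo $\mathfrak m$. So if $U$ is in the block of an element of $B_x$, then the $A'$-component of $x'$ lies in $Hx$. This means $U\in B_x$.

The residue field of $V$ is algebraically closed, so the block idempotents are defined over $V$. Hence $I_\fl$ preserves $B_x$, and $\tilde\sigma x\in Hx$ for all free $x\in A'$. Lemma~\ref{lem:rigid} and compactness give the required lift. It is unique because $H$ acts faithfully on the prime-to-$\ell$ part of $E$. For these lifts, the bijection $A\to B_x$ is $I_\fl$-equivariant.

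\emph{Step 2: self-dual orders.} Let $\cR_x$ be the summand of $\cG_n\otimes\cO$ belonging to $B_x$, viewed as a ring of functions on $A$. It is defined over $V$. Since $\tau$ is perfect and $\delta=1/\{n\}$ on $B_x$, the order $\cR_x$ is self-dual for the form
\[
 (z,z')\longmapsto\{n\}^{-1}\sum_{a\in A}z(a)z'(a).
\]
Cuspidal objects are killed by $1_v$ for $v$ in a proper parabolic subgroup. By Lemma~\ref{lem:shift}, the $B_x$-summand of $\TT\otimes\cO$ is therefore a matrix algebra over $\cR_x$. Hence the $B_x$-component of $\cL\otimes\cO$ is $\{\sum_az(a)\,\pi(x+a):z\in\cR_x\}$.

Let $\mathcal A$ be the ring of $H$-invariant functions on $E_n$ that restrict to an element of $\cR_x$ on $x+A$ for free $x\in A'$, and vanish on the other cosets of $A$. Put $\mathcal F\phi(y)=\{n\}^{-1}\sum_x\phi(x)b_n(x,y)^{-1}$. Since $\sS^{\pm1}\cL=\cL$, for $\phi\in\mathcal A$ the restriction of $\mathcal F^{\pm1}\phi$ to the free cosets lies in $\mathcal A$.

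\emph{Step 3: convolution.} Choose free $x_0,x_1,x_2\in A'$ such that the $n^2$ points $x_2-\gamma^ix_0-\gamma^jx_1$ lie in distinct free orbits. A random triple has this property, since each failure is a linear condition of exponentially small probability.

A nonzero combination modulo $\mathfrak m$ of at most $n^3$ characters of $A'$ is nonzero on at least $|A'|/n^3$ points. Indeed, its translates span a space of dimension at most $n^3$, and their supports cover $A'$. So it is nonzero at some free point. Thus the $n^2$ orbit sums of characters attached to our points are linearly independent modulo $\mathfrak m$ on the free points. It follows that there is an $H$-invariant function $\psi:A'\to\cO$, supported on free points, such that
\[
 \sum_{y\in A'}\psi(y)\,b_n(x_2-\gamma^ix_0-\gamma^jx_1,y)=\delta_{i0}\delta_{j0}.
\]
Let $z_0\in\cR_{x_0}$ and $z_1\in\cR_{x_1}$. Let $\phi_0,\phi_1\in\mathcal A$ be their $H$-invariant extensions by zero. Then $\psi\cdot\mathcal F\phi_0\cdot\mathcal F\phi_1\in\mathcal A$. Its inverse transform at $x_2+a$ is
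\[
 \frac{|A|}{\{n\}^3}\sum_{a_0+a_1=a}z_0(a_0)z_1(a_1).
\]
This function of $a$ lies in $\cR_{x_2}$, and $|A|/\{n\}^2$ is a unit.

By self-duality of the three orders, it follows that for $z\in\cR_{x_2}$ the function $z(a_0+a_1)$ lies in $\cR_{x_0}\otimes\cR_{x_1}$. Setting $a_1=0$ or $a_0=0$ gives $\cR_{x_2}\subset\cR_{x_0}\cap\cR_{x_1}$. By self-duality the three orders are equal. So addition on $A$ extends to the spectrum of this order, and so does inversion, which is an iterated sum. The structure descends to $V$. Finally, take $n$ with $E[\ell^j]\subset A$ and form the schematic closure of $E[\ell^j]$.
\end{proof}

\subsection{Proof of the main theorems}
Write $\tilde\sigma\gamma\tilde\sigma^{-1}=\gamma^{a(\sigma)}$. The character $a:G_K\to\widehat\Z^\times$ is trivial on every $I_\fl$, by Proposition~\ref{prop:flat}. The narrow class number of $K$ is one, so $a=1$. By Lemma~\ref{lem:tate}, the action is a homomorphism
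\[
 \rho:G_K\longrightarrow\Bigl(\prod_\ell\cD_\ell^\times\Bigr)\Big/H.
\]
In particular it is abelian.

Class field theory gives an isomorphism $\Art:\widehat O^\times/\overline{\langle q\rangle}\to G_K^{\mathrm{ab}}$. We normalize it so that $\Art(u)$ acts on roots of unity by $\Nm(u)^{-1}$. The lifts of Proposition~\ref{prop:flat} give characters $r_\fl:O_\fl^\times\to\cD_\ell^\times$ whose product $r$ satisfies $\rho(\Art u)=r(u)^{-1}H$. The adjoint of $\gamma$ for $b_n$ is $\gamma^{-1}$. So \eqref{eq:galtheta} gives
\begin{equation}\label{eq:det}
 r_\fl(u)\,\overline{r_\fl(u)}=\Nm_{K_\fl/\Q_\ell}(u).
\end{equation}

We use two results of $\ell$-adic Hodge theory. First, an $\ell$-divisible group over the fraction field of $V$ extends to $V$ if each of its finite levels does \cite[Proposition~2.3.1]{Ray}. Its Tate module is then crystalline, with Hodge--Tate weights $0$ and $1$. Second, if a character of $G_{K_\fl}$ is crystalline, the corresponding character of $O_\fl^\times$ is $\prod_\iota\iota(u)^{-k_\iota}$. Here $\iota$ runs over the embeddings of $K_\fl$, and the $k_\iota$ are the Hodge--Tate weights \cite[Appendix~B]{Con}. Being crystalline depends only on the restriction to inertia. By Proposition~\ref{prop:flat}, each of the two eigencharacters of $r_\fl$ is therefore a product $\prod_\iota\iota^{k_\iota}$ with $k_\iota\in\{0,1\}$. By \eqref{eq:det}, their exponents are complementary.

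If $\ell$ is not split, then $\cD_\ell\otimes\Q_\ell$ is a field and the two eigencharacters are conjugate. They are not equal, so each is an embedding of $K_\fl$. Thus the $\ell$-component of $r$ comes from a ring isomorphism $O\otimes\Z_\ell\to\cD_\ell$. If $\ell$ is split, each of the two characters $r_\fl$ is $u\mapsto(u,1)$ or $u\mapsto(1,u)$. If the two choices differ, the $\ell$-component of $r$ again comes from a ring isomorphism. If they agree, call $\ell$ \emph{degenerate}. In that case the $\ell$-component of $r(q)$ is trivial, because $\Nm q=1$.

Since $\Art(q)=1$, we have $r(q)=\gamma^m$ for some $m\in\widehat\Z$. If $\ell$ is degenerate, then $n(\ell)\mid m$. Otherwise $\gamma^m$ and $\gamma$ both have order $n(\ell)$ modulo a prime of $\cD_\ell$, so $m$ is prime to $n(\ell)$. The prime $5$ is not degenerate and $n(5)=2$, so $m$ is odd. Given any prime $p$, choose $\ell$ with $n(\ell)=2p^k$ and $k$ large. This $\ell$ is not degenerate, because $m$ is odd. Hence $p\nmid m$. Thus $m$ is a unit, and no prime is degenerate.

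We conclude that $r$ comes from a ring isomorphism $\widehat O\cong\prod_\ell\cD_\ell$, and that $H=\overline{\langle q\rangle}$. So $E\cong K/O$, the two meanings of $E_n$ agree, and $\Art(u)$ acts by $u^{-1}$. This gives the statement about Frobenius elements. An element $u$ fixes all orbits in $E_n$ exactly when it is congruent to a power of $q$ modulo $q^n-1$. This identifies the ray class field and proves Theorem~\ref{thm:reciprocity}.

For Theorem~\ref{thm:modular}, only the first formula in \eqref{eq:theta} remains. Apply \eqref{eq:galtheta} to the unit $\ph=q-1$, which has norm $-1$. We obtain $\theta_n(qx-x)=\theta_n(x)^{-1}$, that is, $b_n(x,qx)=\theta_n(x)^3$. Hence
\[
 \theta_n((i+jq)x)=\theta_n(x)^{i^2+3ij+j^2}=\theta_n(x)^{\Nm(i+jq)}\qquad(i,j\in\Z).
\]

For Corollary~\ref{cor:fields}, note that the characters of $\cG_n$ correspond to the constituents $\prod_fs_{(k_f)}[f]$ of $I(X_c)$. Their number is the coefficient of $z^n$ in
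\[
 \zeta(z)=\exp\sum_n\frac{t_nz^n}n=\frac{(1-z)^2}{1-3z+z^2}=1+z+3z^2+8z^3+21z^4+\cdots.
\]
The values of a character generate the fixed field of the stabilizer of the corresponding object. Every cuspidal object occurs among these constituents, and every nonzero ideal of $O$ divides some $q^n-1$. So the corollary follows from Theorem~\ref{thm:reciprocity}.\qed

\section{Examples and remaining constants}\label{sec:examples}

The rank of $\cZ_n$ is the coefficient of $z^n$ in $\prod_{k\ge1}\zeta(z^k)$. For $n=1,\dots,5$ it is $1,4,10,29,72$. The dimensions are given by \eqref{eq:dim}.

For $n=2$ we have $E_2\cong\Z/5\Z$, on which $q$ acts by $-1$. The two cuspidal objects are the two braidings of the Fibonacci object. Their twists are $e^{\pm4\pi i/5}$, and they cut out $\Q(e^{2\pi i/5})$.

For $n=3$ we have $E_3\cong O/4O$. There are five cuspidal objects, each with $\delta=1/4$. The rank and these dimensions agree with the data of the $2D2$ center in \cite{GI}. The points of order two form one orbit, whose object is fixed by $G_K$. The other four objects are permuted simply transitively by the Galois group of $K(\sqrt{-1},\sqrt\ph)$ over $K$. This field is not cyclotomic.

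We next explain how far \eqref{eq:theta} determines the forms. The ideal $(q^n-1)$ is generated by the Lucas number $L_n$ for odd $n$, and by $\sqrt5F_n$ for even $n$, where $F_n$ is the Fibonacci number. Since $\theta_n$ is well defined and nondegenerate, $\zeta_n$ has order $L_n$ or $5F_n$, respectively. Relabelling by $u\in\widehat O^\times$ raises every $\zeta_n$ to the power $\Nm u$. These norms are the elements of $\widehat\Z^\times$ that are squares modulo $5$. For odd $n$, all choices of $\zeta_n$ are therefore equivalent. For even $n$, a nonsquare changes the sign of the Gauss sum $-\sqrt5F_n$. So each $\theta_n$ is determined up to $O$-linear isometry.

Suppose $n\le5$. The only prime shared by two of $t_2,\dots,t_5$ is $5$, and there $\theta_4$ is determined by $\theta_2$. So one relabelling serves for all $\theta_d$ with $d\le n$, and the modular data are completely determined. If $\ell\mid t_d$, however, the relation $\theta_{\ell d}|_{E_d}=\theta_d^\ell$ leaves one $\ell$-adic digit of $\zeta_d$ unrelated to $\zeta_{\ell d}$. This first happens for $\ell=2$ and $d=3$. We have not determined these digits. In particular, for $n\ge6$ we do not prove that the forms are one of the special levels $k$ of \cite[Section~3.4]{Sch}.

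\section{Conclusion and future directions}

In type $A$, integrality of the fusion rules produces the torsion group $K/O$, and the twists supply its quadratic forms. The integral tube algebra supplies good reduction at every prime, and global reciprocity then identifies the Galois action.

\subsection{Types $D$ and $E$}
Sections~\ref{sec:hopf} and~\ref{sec:integrality} use the Hopf algebra of the series $A$. In types $D$ and $E$ there are elliptic classes other than the Coxeter class, so Lemma~\ref{lem:shift} fails in the form used here. The modular data in those types remain open.

\subsection{Stark units}
The generators in Corollary~\ref{cor:fields} are eigenvalues of matrices over $O$. We have not expressed them as values of an analytic function. It is natural to ask whether some element of $\cG_n$ has the finite quantum dilogarithms of \cite{RW} as its eigenvalues. Such a formula could also settle the constants left open in Section~\ref{sec:examples}.

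\end{document}
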